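\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}

\title[Global Attractors without Fixed Points]{Parametrised Inverse Limits and Global Attractors without Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove Nussbaum's conjecture that a continuous self-map of a closed convex subset of a Banach space has a fixed point whenever it has a compact attractor. Our attractors are inverse limits of $3$-spheres, embedded in a way that resembles the parametrised Brown--Barge--Martin method.
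First, we construct a flow on Hilbert space that has a global attractor of dimension at most three, but no equilibrium and no periodic orbit. Hence the dynamics on a finite-dimensional global attractor cannot always be reproduced on a global attractor in Euclidean space, which decides a problem left open by Robinson and S\'anchez-Gabites.
Second, every infinite-dimensional Banach space carries a continuous map without periodic points whose iterated images approach a compact set at any prescribed rate.
Third, the conjecture fails even for $C^\infty$ maps of Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}

A continuous map of $\R^n$ with a global attractor has a fixed point \cite{Browder}. Asymptotic fixed point theory asks how much of this survives in infinite dimensions, when compactness is assumed only of the long-term behaviour. The question matters for dissipative evolution equations, where fixed points correspond to equilibria and to periodic solutions \cite{Hale}. The terminology used below is collected in Subsection~\ref{ss:attractors}.

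Our starting point is the following conjecture, which goes back to Nussbaum \cite{Nussbaum}. See \cite{MPN,Steinlein} for the history of the subject.

\begin{quote}
\textbf{Conjecture A.} \textit{Let $G$ be a closed convex subset of a Banach space and let $f:G\to G$ be continuous. If some nonempty compact set $\cA\subset G$ with $f(\cA)\subset\cA$ attracts every compact subset of $G$, then $f$ has a fixed point.}
\end{quote}

The conclusion is known under several additional hypotheses. It holds for maps that contract a measure of noncompactness \cite{Nussbaum,HL}. It holds in Hilbert space when each application of $f$ reduces the distance to $\cA$ by a fixed factor \cite{FK,Nussbaum}. If some iterate of $f$ is compact, it holds for $C^1$ maps (see \cite{MPN}), and by a theorem of Cauty \cite{Cauty} for all continuous maps. To our knowledge the conjecture itself has remained open. We show that it is false.

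We draw on the Brown--Barge--Martin (BBM) method \cite{Brown,BM}. It turns the inverse limit of a map of a spine into an attractor by \emph{unwrapping} the spine in a thickening and \emph{smashing} the thickening back. Boyland, de Carvalho and Hall \cite{BCH} extended it to parametrised families. Boro\'nski, \v Cin\v c and Liu \cite{BCL} then treated the smash and the unwrapping as data to be designed along the family. They made the smash so weak that it barely moves points, and they adapted the unwrapping to radial arcs, so that the rotation of the attractor could be read from the spine. Our construction, with the spine $\Sp^3$, has similar features. Our smash is too slow to interfere with a rotation of the spine, and our extensions of the bonding maps are constant along radial arcs near the spine. A key step is to make the parameter of the family a coordinate of the system, and then to hide this coordinate near the attractor.

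\subsection{Statements of the Results}

A \emph{continuum} is a nonempty compact connected metric space. We write $H$ for the separable infinite-dimensional real Hilbert space. Here is our main result.

\begin{theorem}\label{thm:flow}
There exist a continuous flow $\Phi:\R\times H\to H$ and a continuum $\cA\subset H$ such that:
\begin{enumerate}[(i)]
\item $\Phi_t(\cA)=\cA$ for all $t$, and $\cA$ attracts every bounded subset of $H$;
\item $\cA$ is homeomorphic to an inverse limit of $3$-spheres, so $\dim\cA\le 3$;
\item $\Phi_t(z)\ne z$ for every $z\in H$ and every $t\neq0$.
\end{enumerate}
\end{theorem}

Thus $\Phi_1$ is a homeomorphism that violates Conjecture A, as do all of its positive iterates. Acyclic continua carrying homeomorphisms without fixed points, or even without periodic points, are well known \cite{Borsuk,Minc}. It is also known that continua of trivial shape occur as global attractors consisting of equilibria \cite{Garay1}. The difficulty is to have attraction and the absence of fixed points in one system.

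Theorem~\ref{thm:flow} bears on a second problem. Given a finite-dimensional global attractor in a Banach space, one would like a dynamical system on some $\R^n$ whose global attractor carries the same dynamics \cite{Robinson,PRS}. Robinson and S\'anchez-Gabites \cite{RS} embed the discrete-time dynamics in a homeomorphism of $\R^n$ whose attractor lies in a prescribed neighbourhood of the embedded set. They leave open whether the two sets can be made equal. In general they cannot.

\begin{corollary}\label{cor:finite}
For no $n$ is $\Phi_1|_{\cA}$ topologically conjugate to the restriction of a continuous map of $\R^n$ to its global attractor. Likewise, $\Phi|_{\cA}$ is not conjugate to the restriction of a semiflow on $\R^n$ to its global attractor.
\end{corollary}

In Cauty's theorem the images $f^k(G)$ become relatively compact after finitely many steps. The next result shows that no rate of approach to a compact set can replace this hypothesis.

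\begin{theorem}\label{thm:rate}
Let $B$ be an infinite-dimensional Banach space and let $(\epsilon_k)_{k\ge1}$ be positive numbers. There exist a continuous map $f:B\to B$ without periodic points and a continuum $\cA=f(\cA)$ such that
\[
\dist(f^k(z),\cA)\le\epsilon_k\qquad\text{for all } z\in B \text{ and } k\ge1 .
\]
\end{theorem}

As $f(B)$ is bounded, $f$ maps a closed ball into itself. So Conjecture A fails for bounded $G$ as well. Finally, smoothness does not rescue it.

\begin{theorem}\label{thm:smooth}
There exist a $C^\infty$ map $f:H\to H$ without fixed points and a continuum $\cA=f(\cA)$ which is stable and attracts every compact subset of $H$.
\end{theorem}

We do not obtain smoothness and attraction of bounded sets in a single example. Nor does Corollary~\ref{cor:finite} apply to compact semiflows, such as those of parabolic equations. Two questions therefore remain.

\begin{question}
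Does a $C^1$ map of $H$ with a global attractor have a fixed point?
\end{question}

\begin{question}
Can the dynamics on a finite-dimensional global attractor of a \emph{compact} semiflow be reproduced on a global attractor in some $\R^n$?
\end{question}

Besides the BBM method we borrow three ideas. Symmetric sphere maps of degree zero were used by Conner and Floyd \cite{CF} to construct periodic maps without fixed points. Building a flow from a sequence of circle actions with rapidly growing periods is in the spirit of Anosov and Katok \cite{AK}. Homeomorphisms that delete a point of Hilbert space are due to Klee \cite{Klee} and Bessaga \cite{Bessaga}, and were applied to differential equations by Garay \cite{Garay2}.

Section~\ref{s:prelim} fixes the notation. In Section~\ref{s:sphere} we construct the bonding maps and the flow on their inverse limit. Section~\ref{s:flow} contains the proofs of Theorem~\ref{thm:flow} and Corollary~\ref{cor:finite}. Theorems~\ref{thm:rate} and~\ref{thm:smooth} are proved in Sections~\ref{s:rate} and~\ref{s:smooth}.

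\section{Preliminaries}\label{s:prelim}

\subsection{Inverse Limits and Parametrised Extensions}\label{ss:limits}

Let $\HH=\C\oplus\C\mathbf j$ denote the quaternions, and let $\Sp^3\subset\HH$ be the group of unit quaternions. We give $\X=\HH^{\N_0}$ the product topology and put $K=(\Sp^3)^{\N_0}\subset\X$. For continuous maps $F_j:\Sp^3\to\Sp^3$, $j\geq 0$, the \emph{inverse limit}
\[
A=\{x\in K : x_j=F_j(x_{j+1})\text{ for all }j\ge0\}
\]
is a continuum of dimension at most $3$.

A \emph{family of extensions} of $(F_j)$ consists of continuous maps $\R\times\HH\to\Sp^3$, $(s,\xi)\mapsto F^s_j(\xi)$, such that
\begin{equation}\label{eq:radial}
F_j^s(\xi)=F_j(\xi/|\xi|)\qquad\text{whenever }|\xi|\ge 3/4 .
\end{equation}
Given such a family, we write every $x\in\X$ as $x=b(s,x)+y(s,x)$, where
\[
b_j(s,x)=F_j^s(x_{j+1}),\qquad y_j(s,x)=x_j-b_j(s,x).
\]
Note that $b(s,x)\in K$. We call $y_j$ the \emph{defect} at level $j$. By \eqref{eq:radial}, for each $s$ we have $x\in A$ if and only if $y(s,x)=0$.

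As in \cite{BM}, a bonding map is unwrapped by passing to its graph, here the set $\{y_j=0\}$. A smash at level $j$ is a contraction of $y_j$. In $\X$ there is room to do this at all levels at once, so we shall not need Brown's approximation theorem.

For positive weights $\mu_j$ with $\sum\mu_j^2<\infty$, let
\[
E_\mu=\Big\{x\in\X:\ \|x\|^2:=\sum_j\mu_j^2|x_j|^2<\infty\Big\}.
\]
This is a separable Hilbert space containing $K$, and on $K$ the norm topology is the product topology.

\begin{lemma}\label{lem:near}
Let $(s_k)$ be any sequence of real numbers. The following statements hold both in $\X$ and in $E_\mu$.
\begin{enumerate}[(a)]
\item If $x^k\to a\in A$, then $y(s_k,x^k)\to0$.
\item If $y(s_k,x^k)\to0$, then a subsequence of $(x^k)$ converges to a point of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x^k\to a\in K$. By \eqref{eq:radial}, $b_j(s_k,x^k)\to F_j(a_{j+1})$ for every $j$. If $a\in A$, this says that $b(s_k,x^k)\to a$ in $K$, which gives (a). For (b), pass to a subsequence along which $b(s_k,x^k)$ converges to some $a\in K$. Then $x^k\to a$, so $a_j=F_j(a_{j+1})$ for every $j$.
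\end{proof}

\subsection{Attractors and Deleting Homeomorphisms}\label{ss:attractors}

A set $\cA$ \emph{attracts} a set $D$ under a map $f$ if $\sup_{z\in D}\dist(f^k(z),\cA)\to0$ as $k\to\infty$. A \emph{global attractor} is a nonempty compact set $\cA=f(\cA)$ that attracts all bounded sets. The definitions for flows and semiflows are analogous. A compact set $\cA$ is \emph{stable} if each of its neighbourhoods contains the forward orbit of a smaller one. A stable set that attracts every point attracts every compact set. Indeed, if the forward orbit of an open set $V'\supset\cA$ lies in $V$, then the open sets $f^{-k}(V')$ cover the space, and finitely many of them cover a given compact set.

We use the following theorem of Klee and Bessaga \cite{Klee,Bessaga}. \emph{If $L$ is an infinite-dimensional Hilbert space, there is a homeomorphism $\beta:L\setminus\{0\}\to L$ with $\beta(w)=w$ for $\|w\|\ge1$.}

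\begin{lemma}\label{lem:delete}
Let $E$ and $L$ be Hilbert spaces, with $L$ infinite-dimensional, and let $A\subset E$ be nonempty and compact. Put
\[
Z=\big(E\times(L\setminus\{0\})\big)\cup\big(A\times\{0\}\big).
\]
There is a homeomorphism $\Xi:Z\to E\times L$ which preserves the first coordinate and moves $(x,w)$ by at most $2\dist(x,A)$.
\end{lemma}

\begin{proof}
Write $d=\dist(x,A)$. Set $\Xi(x,w)=(x,d\,\beta(w/d))$ if $d>0$, and $\Xi(x,w)=(x,w)$ if $d=0$. This is a bijection, and a homeomorphism over $E\setminus A$. Since $\beta$ moves points by at most $2$, both $\Xi$ and $\Xi^{-1}$ move points by at most $2d$. Hence both are also continuous at the points with $d=0$.
\end{proof}

\section{Auxiliary Lemmas on Maps of the $3$-Sphere}\label{s:sphere}

Left multiplication by $e^{i\vartheta}$ is the Hopf flow on $\Sp^3$. We need a null-homotopic map that nearly carries a slow Hopf flow to a fast one, together with a null-homotopy that varies slowly in the rotating frame.

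\begin{lemma}\label{lem:bond}
There is a constant $C$ with the following property. For every $n\ge2$ and $N=n^3$ there are a smooth surjection $F:\Sp^3\to\Sp^3$, a smooth map $\R\times\HH\to\Sp^3$, $(\vartheta,\xi)\mapsto G^\vartheta(\xi)$, and a number $\Lambda\ge N$, such that:
\begin{enumerate}[(a)]
\item $e^{iN\vartheta}G^\vartheta(\xi)=F(e^{i\vartheta}\xi/|\xi|)$ whenever $|\xi|\ge3/4$;
\item $|\partial_\vartheta G^\vartheta(\xi)|\le Cn^2$ everywhere;
\item each $G^\vartheta$ is $\Lambda$-Lipschitz, and $|DG^\vartheta(b+\eta)\,\eta|\le\Lambda/(1+|\eta|)$ for all $b\in\Sp^3$ and $\eta\in\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map
\[
P:\Sp^3\to\Sp^3,\qquad P(u+v\mathbf j)=\frac{u^N+v^N\mathbf j}{|u^N+v^N\mathbf j|},
\]
has degree $N^2=n^6$ and satisfies $P(e^{i\vartheta}\xi)=e^{iN\vartheta}P(\xi)$. The hemisphere $\{\operatorname{Re}\xi>0\}$ contains $n^6$ disjoint balls of radius $cn^{-2}$, where $c>0$ is an absolute constant. On each of them place a rescaled copy of one fixed smooth map from the unit ball to $\Sp^3$, of degree $-1$ and equal to $1$ near the boundary. Extend by the constant $1$. We obtain a smooth map $Q:\Sp^3\to\Sp^3$ of degree $-n^6$, with Lipschitz constant at most $C_0n^2$ for an absolute constant $C_0$.

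Let $F(\xi)=P(\xi)Q(\xi)$. Degrees add under pointwise multiplication in $\Sp^3$, so $F$ is null-homotopic. Every fibre of $P$ is invariant under $u\mapsto e^{2\pi i/N}u$, and so it contains a point with $\operatorname{Re}u\le0$. There $Q=1$, so $F$ is onto.

As $\Sp^3$ is simply connected, there is a smooth map $h:\R\times[0,\infty)\to\Sp^3$, $2\pi$-periodic in the first variable, with $h(\vartheta,r)=1$ for $r\le1/2$ and $h(\vartheta,r)=e^{i\vartheta}$ for $r\ge3/4$. We fix it independently of $n$. For $\xi\in\Sp^3$ and $r\ge1/4$ put
\[
G^\vartheta(r\xi)=P(\xi)\,Q\big(h(\vartheta,r)\xi\big).
\]
For $1/4\le r\le1/2$ this equals $F(\xi)$. Since $F$ is null-homotopic, we can extend it smoothly over the ball of radius $1/4$, independently of $\vartheta$. Item (a) follows from the equivariance of $P$, and (b) holds with $C=C_0\sup|\partial_\vartheta h|$.

The map $G^\vartheta$ is periodic in $\vartheta$, and constant along rays where $|\xi|\ge3/4$. Hence $\|DG^\vartheta(\xi)\|\le\Lambda'/(1+|\xi|)$ for some $\Lambda'$, and $DG^\vartheta(\xi)\xi=0$ for $|\xi|\ge1$. If $|\eta|\ge2$, then $DG^\vartheta(b+\eta)\eta=-DG^\vartheta(b+\eta)b$ has norm at most $\Lambda'/|\eta|$. If $|\eta|\le2$, its norm is at most $2\Lambda'$. So (c) holds with $\Lambda=\max\{6\Lambda',N\}$.
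\end{proof}

The point of the lemma is that the bound in (b) is $o(N)$. We now choose $n_j$ inductively, and denote by $N_j,F_j,G_j,\Lambda_j$ the corresponding objects. Put
\[
\Pi_j=\Lambda_0\cdots\Lambda_{j-1},\qquad c_j=\frac{2^{-j}}{\Pi_j},\qquad \omega_j=\frac1{N_0\cdots N_{j-1}},
\]
with $\Pi_0=c_0=\omega_0=1$, and take $n_j\ge\max\{2,C/c_j\}$. Note that
\begin{equation}\label{eq:constants}
\Lambda_jc_{j+1}=c_j/2,\qquad \Pi_j\omega_j\ge1,\qquad\omega_j\to0 .
\end{equation}
Let $R_j^t$ be left multiplication by $e^{i\omega_jt}$, and define
\[
F_j^s=R_j^s\circ G_j^{\,\omega_{j+1}s}\circ R_{j+1}^{-s}.
\]
By Lemma~\ref{lem:bond}(a) this is a family of extensions of $(F_j)$. Each $F_j^s$ satisfies the bounds of Lemma~\ref{lem:bond}(c) with constant $\Lambda_j$. Since $Cn_j^2\omega_{j+1}\le C/n_j\le c_j$, Lemma~\ref{lem:bond}(b) gives
\begin{equation}\label{eq:almost}
\big|F_j^{s+t}(R_{j+1}^t\xi)-R_j^tF_j^s(\xi)\big|\le c_j|t|\qquad(s,t\in\R,\ \xi\in\HH).
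\end{equation}
Until the end of Section~\ref{s:rate}, the symbols $A$, $b$ and $y$ refer to this family.

The next lemma allows us to prescribe new defects, advance the parameter, and rotate all levels, in a single move.

\begin{lemma}\label{lem:move}
Let $s,t\in\R$, $T\ge|t|$ and $x,z\in\X$, and write $b_j=b_j(s,x)$. Assume that
\begin{equation}\label{eq:hyp}
\big|F_j^s(b_{j+1}+z_{j+1})-b_j\big|\le c_jT\qquad\text{for all }j\geq 0.
\end{equation}
Then there is exactly one $x'\in\X$ such that $y_j(s+t,x')=R_j^tz_j$ for all $j$, and
\begin{equation}\label{eq:char}
\Pi_j\,\big|b_j(s+t,x')-R_j^tb_j\big|\to0\qquad\text{as }j\to\infty.
\end{equation}
It satisfies $|b_j(s+t,x')-R_j^tb_j|\le4c_jT$. For fixed $T$, it depends continuously on $(s,t,x,z)$.
\end{lemma}

\begin{proof}
For $m\ge0$ put $b^m_m=R_m^tb_m$, and define by downward induction
\[
b_j^m=F_j^{s+t}\big(b^m_{j+1}+R_{j+1}^tz_{j+1}\big),\qquad j<m.
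\]
By \eqref{eq:almost} and \eqref{eq:hyp} we have $|b_m^{m+1}-b_m^m|\le2c_mT$. The Lipschitz bounds then give
\[
|b_j^{m+1}-b_j^m|\le\frac{\Pi_m}{\Pi_j}\,2c_mT=\frac{2^{1-m}T}{\Pi_j},\qquad j\le m.
\]
Hence $b_j^m$ converges as $m\to\infty$, uniformly in the data, to some $b'_j$ with $|b'_j-R_j^tb_j|\le4c_jT$. Put $x'_j=b'_j+R_j^tz_j$. Passing to the limit in the recursion gives $b'_j=F_j^{s+t}(x'_{j+1})$. This proves existence, the estimate and continuity.

Suppose that $x''$ is another solution. It has the same defects as $x'$, so
\[
|x'_j-x''_j|=|b_j(s+t,x')-b_j(s+t,x'')|\le\Lambda_j|x'_{j+1}-x''_{j+1}|.
\]
The sequence $\Pi_j|x'_j-x''_j|$ is therefore nondecreasing. By \eqref{eq:char} it tends to zero, so $x'=x''$.
\end{proof}

If $x=a\in A$ and $z=0$, then $b(s,a)=a$ and \eqref{eq:hyp} holds trivially. The resulting point $\phi_t(a)$ is the unique point of $A$ with
\begin{equation}\label{eq:phi}
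\Pi_j\,|\phi_t(a)_j-R_j^ta_j|\to0.
\end{equation}
This condition does not involve $s$. By Lemma~\ref{lem:move}, $\phi$ is a continuous flow on $A$.

\begin{lemma}\label{lem:phi}
\begin{enumerate}[(a)]
\item We have $\phi_t(a)\ne a$ for all $a\in A$ and $t\ne0$.
\item Let $(s_k,t_k,x^k,z^k)$ satisfy the hypotheses of Lemma~\ref{lem:move} with a common $T$, and let $x'^k$ be the resulting points. If $t_k\to t$, $x^k\to a\in A$ and $z^k\to0$, then $x'^k\to\phi_t(a)$ in $\X$, whatever the sequence $(s_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\phi_t(a)=a$, then $\Pi_j|1-e^{i\omega_jt}|\to0$ by \eqref{eq:phi}. By \eqref{eq:constants}, this quantity is at least $|t|/2$ for large $j$. So $t=0$.

(b) The defects $y(s_k+t_k,x'^k)$ tend to zero. By Lemma~\ref{lem:near}(b), every subsequence of $(x'^k)$ has a further subsequence converging to some $a'\in A$, and along it $b(s_k+t_k,x'^k)\to a'$. By Lemma~\ref{lem:near}(a), $b(s_k,x^k)\to a$. The estimate in Lemma~\ref{lem:move} passes to the limit and gives $|a'_j-R_j^ta_j|\le4c_jT$. Hence $a'=\phi_t(a)$ by \eqref{eq:phi}.
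\end{proof}

\section{A flow without closed orbits}\label{s:flow}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $E=E_\mu$ with $\mu_j=2^{-j}c_j$.

\medskip
\noindent\textbf{Step 1. The choice of the smash.}

\smallskip
Let $\psi_j^t$ be the flow on $\HH$ of the Lipschitz equation
\[
\dot\eta=-\min\{1,\,c_j(1+|\eta|)\}\,\eta .
\]
It commutes with the rotations $R_j^{t'}$, and $|\psi_j^t(\eta)|\le e^{|t|}|\eta|$. The rate of contraction is always at least $c_j$, and equals $1$ where $|\eta|\ge1/c_j$. Therefore, for $t\geq 0$,
\begin{equation}\label{eq:decay}
|\psi_j^t(\eta)|\le e^{-c_jt}|\eta|,\qquad |\psi_j^t(\eta)|\le\max\{1/c_j,\ e^{-t}|\eta|\}.
\end{equation}
This smash has very little effect on the preceding level. By Lemma~\ref{lem:bond}(c), for $b\in\Sp^3$ the curve $t\mapsto F_j^s(b+\psi_{j+1}^t(\eta))$ has speed at most $\Lambda_jc_{j+1}=c_j/2$. Thus, for $b_j=b_j(s,x)$ and $y_j=y_j(s,x)$,
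\begin{equation}\label{eq:slow}
\big|F_j^s\big(b_{j+1}+\psi^t_{j+1}(y_{j+1})\big)-b_j\big|\le c_j|t|/2 .
\end{equation}

\medskip
\noindent\textbf{Step 2. A time-dependent system attracted to $A$.}

\smallskip
By \eqref{eq:slow}, Lemma~\ref{lem:move} applies with $z_j=\psi_j^t(y_j(s,x))$ and any $T\ge|t|$. Denote the resulting point by $\Theta_{s,t}(x)$. Condition \eqref{eq:char} is preserved when two such moves are composed. So uniqueness gives
\begin{equation}\label{eq:cocycle}
\Theta_{s,0}=\mathrm{id},\qquad\Theta_{s+t,t'}\circ\Theta_{s,t}=\Theta_{s,t+t'},\qquad\Theta_{s,t}|_A=\phi_t .
\end{equation}

We have $|\Theta_{s,t}(x)_j|\le1+e^{|t|}(1+|x_j|)$, so $\Theta_{s,t}$ preserves $E$. The same bound shows that, if $(x^k)$ converges in $E$ and $(t_k)$ is bounded, then the tails of the series $\|\Theta_{s_k,t_k}(x^k)\|^2$ are uniformly small. For such sequences, coordinatewise convergence implies convergence in norm. It follows that $\Theta:\R^2\times E\to E$ is continuous. By Lemmas~\ref{lem:near}(a) and~\ref{lem:phi}(b), it also follows that
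\begin{equation}\label{eq:uniform}
x^k\to a\in A,\quad t_k\to t\quad\Longrightarrow\quad\Theta_{s_k,t_k}(x^k)\to\phi_t(a)\ \text{ for every sequence }(s_k).
\end{equation}

\begin{claim}\label{cl:attract}
Let $D\subset E$ be bounded. Then $\dist(\Theta_{s,t}(x),A)\to0$ as $t\to+\infty$, uniformly in $x\in D$ and $s\in\R$.
\end{claim}

\begin{proof}
Since $K$ is bounded, there is $M$ with $\|y(s,x)\|\le M$ for all $x\in D$ and all $s$. Fix $J$. Apply the first bound in \eqref{eq:decay} for $j\le J$ and the second for $j>J$. This gives
\[
\big\|y\big(s+t,\Theta_{s,t}(x)\big)\big\|^2\le e^{-2c_Jt}M^2+e^{-2t}M^2+\sum_{j>J}4^{-j}.
\]
So these defects tend to zero uniformly, and the claim follows from Lemma~\ref{lem:near}(b).
\end{proof}

\medskip
\noindent\textbf{Step 3. The parameter as a coordinate.}

\smallskip
Let $L=L^2(\R)$, with real scalars, and let $(U_tw)(r)=w(r-t)$. For $w\ne0$ the function
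\[
\vartheta\mapsto\int_\R w(r)^2\tanh(r-\vartheta)\,dr
\]
decreases strictly from $\|w\|^2$ to $-\|w\|^2$, and it is jointly continuous in $(\vartheta,w)$. Its unique zero $\theta(w)$ is therefore continuous on $L\setminus\{0\}$. Moreover $\theta(e^{-t}U_tw)=\theta(w)+t$.

On the set $Z\subset E\times L$ of Lemma~\ref{lem:delete}, define
\[
\Psi_t(x,w)=\big(\Theta_{\theta(w),t}(x),\ e^{-t}U_tw\big)\ \text{ if }w\ne0,\qquad \Psi_t(a,0)=(\phi_t(a),0)\ \text{ if }a\in A.
\]
By \eqref{eq:cocycle} this is an action of $\R$. It is jointly continuous where $w\ne0$. At the points of $\cA:=A\times\{0\}$ it is jointly continuous by \eqref{eq:uniform}, although $\theta$ has no limit there. The continuum $\cA$ is invariant, and by Claim~\ref{cl:attract} it attracts every bounded subset of $Z$.

If $w\ne0$, the norm of the second coordinate decreases strictly along the orbit. On $\cA$ there is no closed orbit, by Lemma~\ref{lem:phi}(a). So $\Psi_t$ has no fixed point for $t\ne0$.

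Finally, identify $H$ with $E\times L$ and put $\Phi_t=\Xi\circ\Psi_t\circ\Xi^{-1}$. By Lemma~\ref{lem:delete}, $\Xi$ fixes $\cA$ pointwise, and both $\Xi$ and $\Xi^{-1}$ multiply the distance to $\cA$ by at most $3$. Hence $\Phi$ has properties (i)--(iii).
\end{proof}

\begin{remark}
A continuous extension of $\Theta$ to all of $E\times L$ would need a value of the parameter on $(E\setminus A)\times\{0\}$. We remove this set instead. That the removal does not change the topology of the space is where infinite dimension is essential.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
We use Browder's theorem \cite{Browder} in the following form. Let $g:\R^n\to\R^n$ be continuous, let $D_0$ be a closed ball, and let $D_1$ be an open ball containing the forward orbit of $D_0$. If $g^m(D_1)\subset D_0$ for some $m\geq1$, then $g$ has a fixed point.

If $g$ has a global attractor, take for $D_0$ a ball containing it in its interior. The forward orbit of $D_0$ is bounded, so $D_1$ and $m$ exist. The resulting fixed point lies in the attractor. Since $\Phi_1$ has no fixed point, the first assertion follows. For a semiflow, apply this to the time-one map.
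\end{proof}

\section{Attraction at a prescribed rate}\label{s:rate}

We now give up invertibility, and use a smash which annihilates each defect in finitely many steps. A point whose first defects vanish shares its first coordinates with a point of $A$. Its distance to $A$ then depends only on the weights, which we are free to choose last.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We regard $B$ as a real space, and we may assume that $\epsilon_k$ decreases to zero.

Define $\Upsilon_j:\HH\to\HH$ by $\Upsilon_j(\eta)=0$ if $|\eta|\le c_j$, and $\Upsilon_j(\eta)=\eta-c_j\eta/|\eta|$ otherwise. This map moves points by at most $c_j$. By \eqref{eq:slow} and \eqref{eq:constants}, Lemma~\ref{lem:move} applies with $t=T=1$ and
\[
z_j=\Upsilon_j\big(\psi_j^1(y_j(s,x))\big).
\]
Denote the resulting point by $S_s(x)$. It is continuous in $(s,x)$, and $S_s=\phi_1$ on $A$.

Put $\rho_j=3+1/c_j$, and let $W=\{x\in\X:|x_j|\le\rho_j\text{ for all }j\}$. This is a compact set containing $A$. For $x\in W$ we have $|y_j(s,x)|\le\rho_j+1$, and so $|z_j|\le\rho_j-1$ by \eqref{eq:decay}. Hence $S_s(W)\subset W$. Let $k_j=\lceil(\rho_j+1)/c_j\rceil$, which increases with $j$. Each step lowers the $j$-th defect by at least $c_j$, or makes it zero. Thus
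\begin{equation}\label{eq:kill}
y_j\big(s+k,\ S_{s+k-1}\circ\dots\circ S_s(x)\big)=0\qquad\text{for all }x\in W,\ s\in\R,\ k\ge k_j .
\end{equation}

Next we place $W$ in $B$. The space $B$ contains a normalised basic sequence \cite[Theorem 1.a.5]{LT}. Its coefficient functionals are uniformly bounded, and extend to $B$ by the Hahn--Banach theorem. Split the sequence into a sequence $(v_m)_{m\ge0}$ and infinitely many blocks of four vectors. The blocks give linear maps $V_j:\HH\to B$ of norm at most $2$, and bounded linear maps $V_j^*:B\to\HH$, with
\[
V_j^*V_j=\mathrm{id},\qquad V_j^*V_l=0\ \ (l\ne j),\qquad V_j^*v_m=0 .
\]
Choose $\mu_j>0$ with $2\mu_j(\rho_j+1)\le2^{-j-2}\epsilon_{k_j}$. Then
\[
\iota(x)=\sum_j\mu_jV_jx_j
\]
defines an embedding $\iota:W\to B$. Put $\cA=\iota(A)$ and $d(x)=\dist(\iota(x),\cA)$. Let $p(z)_j$ be the point of the ball $\{|\xi|\le\rho_j\}$ nearest to $\mu_j^{-1}V_j^*z$. This defines a continuous map $p:B\to W$.

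The parameter will be stored on the polygonal ray $\gamma:[0,\infty)\to B$ given by $\gamma(m+r)=(1-r)v_m+rv_{m+1}$ for $0\le r\le1$. It is injective, and $\|\gamma\|\le1$. Points $\gamma(s),\gamma(s')$ with $|s-s'|\ge2$ differ by at least $1/2$ in some coefficient, so $\gamma$ is a closed embedding. By Tietze's theorem, $\gamma^{-1}$ extends to a continuous function $\theta:B\to[0,\infty)$.

For $z\in B$ write $x=p(z)$. If $x\in A$, put $f(z)=\iota(\phi_1(x))$. Otherwise put
\[
f(z)=\iota(S_s(x))+d(S_s(x))\,\gamma(s+1),\qquad\text{where }s=\theta\Big(\frac{z-\iota(x)}{d(x)}\Big).
\]
This map is continuous at points with $x\notin A$. At points with $x\in A$ it is continuous by Lemmas~\ref{lem:near}(a) and~\ref{lem:phi}(b), because $\gamma$ is bounded. Also $f\circ\iota=\iota\circ\phi_1$ on $A$, so $f(\cA)=\cA$.

If $z=\iota(x)+d(x)\gamma(s)$ with $x\in W\setminus A$, the formula for $f(z)$ recovers exactly this $x$ and this $s$. So for each $z\in B$ there is $s\ge0$ such that, for all $k\ge1$,
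\[
f^k(z)=\iota(x^k)+d(x^k)\gamma(s+k),\qquad x^k=S_{s+k-1}\circ\dots\circ S_s(p(z)).
\]
Fix $k$, and let $m$ be the number of indices $j$ with $k_j\le k$. By \eqref{eq:kill} and \eqref{eq:radial}, we have $x^k_j\in\Sp^3$ for $j<m$, and $x^k_j=F_j(x^k_{j+1})$ for $j<m-1$. The maps $F_j$ are onto, so some $a\in A$ satisfies $a_j=x^k_j$ for all $j<m$. Since $k_j>k$ for $j\ge m$, we obtain
\[
\dist(f^k(z),\cA)\le2d(x^k)\le2\sum_{j\ge m}2\mu_j(\rho_j+1)\le\epsilon_k .
\]
In particular every periodic point of $f$ lies in $\cA$. By Lemma~\ref{lem:phi}(a) there is none.
\end{proof}

\section{A smooth example}\label{s:smooth}

The two constructions above lose regularity in two places: the bonding maps respect the rotations only approximately, and the parameter is undefined at $w=0$. Here we use an exact symmetry of order six, and we stop the smash near $w=0$ while the orbit is pushed away from that set.

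\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
We divide the proof into three steps.

\medskip
\noindent\textbf{Step 1. The bonding map and the smash.}

\smallskip
The isometry $R(u+v\mathbf j)=-u+e^{2\pi i/3}v\mathbf j$ of $\HH$ has order six, preserves orientation, and fixes no point of $\Sp^3$. We start from the construction of Conner and Floyd \cite{CF}. The map $u+v\mathbf j\mapsto u^3+\bar v^2\mathbf j$, normalised to take values in $\Sp^3$, commutes with $R$ and has degree $-6$. Take a small ball with six disjoint images under the powers of $R$. Raise the degree by one inside it, and modify the map on the other five balls by symmetry. This gives a smooth null-homotopic map $F_*:\Sp^3\to\Sp^3$ commuting with $R$.

Choose a smooth map $G_*:\HH\to\Sp^3$ equal to $F_*(\xi/|\xi|)$ for $|\xi|\ge1/2$. The maps $G_*$ and $RG_*R^{-1}$ agree on that set. The obstruction to a homotopy between them, relative to that set, lies in $\pi_4(\Sp^3)$, and composition with the null-homotopic map $F_*$ kills it. So there is a smooth homotopy $F^s$, $0\le s\le1$, from $F^0=F_*G_*$ to $RF^0R^{-1}$, which is stationary for $|\xi|\ge3/4$ and for $s$ near $0$ and $1$. Extend it to all $s\in\R$ by
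\[
F^{s+1}=RF^sR^{-1}.
\]
Using $F^s$ at every level, we get a family of extensions of the bonding maps $F_j=F_*\circ F_*$. It is $6$-periodic in $s$, and all its derivatives are bounded. From now on $A$ and $y$ refer to this family, and $E=E_\mu$ with $\mu_j=2^{-j}$. Acting on each coordinate, $R$ is an isometry of $E$. It preserves $A$, has no fixed point in $A$, and satisfies $y(s+1,Rx)=Ry(s,x)$.

Let $Y_j(s,x)\in E$ be the vector whose coordinates vanish beyond level $j$, and are otherwise given by
\[
(Y_j)_j=-\frac{y_j}{\sqrt{1+|y_j|^2}},\qquad (Y_j)_l=DF^s(x_{l+1})\,(Y_j)_{l+1}\quad(l<j),
\]
where $y_j=y_j(s,x)$. Along $Y_j$ the defect $y_j$ has derivative $(Y_j)_j$, and all other defects are constant. Put
\[
Y=\sum_j\nu_jY_j,\qquad \delta(x)=\sum_j\nu_j\sum_{l=0}^5\frac{|y_j(l,x)|^2}{1+|y_j(l,x)|^2}.
\]
Each summand is bounded, together with each of its derivatives. So we can choose $\nu_j>0$ so small that $Y$ and $\delta$ are $C^\infty$, with derivatives of every order bounded, and
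\[
\delta\le1,\qquad|D\delta\cdot Y|\le1/4 .
\]
The function $\delta$ is $R$-invariant and vanishes exactly on $A$.

Let $\Gamma_s^t$ be the flow of $Y(s,\cdot)$. It fixes $A$ pointwise, and $\Gamma_{s+1}^tR=R\Gamma_s^t$. Along it each $|y_j(s,\cdot)|$ decreases to zero, so $\|y(s,\cdot)\|$ decreases to zero by dominated convergence. Lemma~\ref{lem:near} now gives two facts:
\begin{enumerate}[(a)]
\item $\dist(\Gamma_s^t(x),A)\to0$ as $t\to+\infty$, for all $s$ and $x$;
\item $\sup\{\dist(\Gamma_s^t(x),A): s\in\R,\ t\ge0\}\to0$ as $\dist(x,A)\to0$.
\end{enumerate}

\medskip
\noindent\textbf{Step 2. The definition of $f$.}

\smallskip
Let $U$ be the right shift on $\ell^2=\ell^2(\N_0)$, and let $\mathbf e_0$ be the first basis vector. For $w\ne0$ let $\theta(w)$ be the unique zero of $\vartheta\mapsto\sum_lw_l^2\tanh(l-\vartheta)$, and put
\[
\sigma(w)=\sum_l\frac{w_l^2}{\cosh^2(l-\theta(w))}\in(0,\|w\|^2].
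\]
For $\lambda>0$ we have $\theta(\lambda Uw)=\theta(w)+1$ and $\sigma(\lambda Uw)=\lambda^2\sigma(w)$. The function defining $\theta$ has bounded derivatives of all orders for $\|w\|\le1$, and its $\vartheta$-derivative at the zero is $-\sigma(w)$. By implicit differentiation, $\theta$ and $\sigma$ are smooth, and for $0<\|w\|\le1$ each of their derivatives of positive order is $O(\sigma^{-m})$ for some $m$.

Let $\chi(r)=e^{-1/r}$ for $r>0$ and $\chi(r)=0$ for $r\le0$. Write $q=\|w\|^2$ and $\delta=\delta(x)$, and put
\[
\tau(x,w)=\delta^2\,\chi(q-2\delta)\,\chi(\sigma(w)),\qquad\tau(x,0)=0 .
\]
On $H=E\times\ell^2$ define
\[
f(x,w)=\bigg(R\,\Gamma^{\tau(x,w)}_{\theta(w)}(x),\ \ \sqrt{\frac{1+3\delta}{1+q}}\;Uw+\chi(\delta-q)\,\mathbf e_0\bigg),
\]
where the first coordinate means $Rx$ if $w=0$. On $\cA:=A\times\{0\}$ the map $f$ acts as $R$.

Smoothness needs checking only for the first coordinate at $w=0$. For $0\le\tau\le1$ we can write $\Gamma_s^\tau(x)-x=\tau\int_0^1Y(s,\Gamma_s^{r\tau}(x))\,dr$, and the integral has bounded derivatives of all orders in $(\tau,s,x)$. So, for $0<\|w\|\le1$, the function $\Gamma^{\tau(x,w)}_{\theta(w)}(x)-x$ and each of its derivatives are $O(\sigma^{-m}e^{-1/\sigma})$ for some $m$. They are therefore $O(\|w\|^2)$, and the extension by zero is $C^\infty$.

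\medskip
\noindent\textbf{Step 3. The orbits of $f$.}

\smallskip
Denote by $q',\delta'$ the values of $q,\delta$ at $f(x,w)$. Then
\begin{equation}\label{eq:q}
q'=\frac{(1+3\delta)q}{1+q}+\chi(\delta-q)^2\le\frac q{1+q}+4\delta,\qquad\delta'\le\delta+\frac{\delta^2}4 .
\end{equation}
Let $\Omega=\{q>2\delta\}$. On $\Omega$ we have $q'>2\delta(1+3\delta)/(1+2\delta)\ge2\delta+\frac23\delta^2$, and so
\begin{equation}\label{eq:gap}
q'-2\delta'>\delta^2/6 .
\end{equation}
In particular $f(\Omega)\subset\Omega$.

Outside $\Omega$ we have $\tau=0$, so $x$ is mapped to $Rx$ and $\delta'=\delta$. A point outside $\Omega\cup\cA$ has $\delta>0$, and hence $q'>0$ and $q'\ge q(1+3\delta)/(1+2\delta)$. Its orbit therefore enters $\Omega$.

Now let $(x^k,w^k)$, $k\ge0$, be an orbit in $\Omega$, with values $q_k,\delta_k,\tau_k$, and let $s=\theta(w^0)$. Each $w^{k+1}$ is a positive multiple of $Uw^k$. Hence $\theta(w^k)=s+k$, the ratio $\sigma(w^k)/q_k$ is constant, and
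\begin{equation}\label{eq:orbit}
x^k=R^k\,\Gamma_s^{t_k}(x^0),\qquad t_k=\tau_0+\dots+\tau_{k-1}.
\end{equation}
Suppose that $x^0\notin A$ and that $(t_k)$ is bounded. Then $\delta_k$ is bounded away from zero. By \eqref{eq:gap}, so are $q_k-2\delta_k$ and $\sigma(w^k)$, and therefore so is $\tau_k$. This contradicts the boundedness of $(t_k)$. Thus $x^0\in A$ or $t_k\to\infty$, and in both cases $\dist(x^k,A)\to0$ by (a). Then $\delta_k\to0$. By \eqref{eq:q}, the finite number $\bar q=\limsup q_k$ satisfies $\bar q\le\bar q/(1+\bar q)$, so $\bar q=0$. We conclude that $\cA$ attracts every point.

It remains to check stability. Before an orbit enters $\Omega$, its first coordinate keeps a constant distance from $A$. Afterwards it is given by \eqref{eq:orbit}. By (b), the first coordinate of an orbit starting sufficiently near $\cA$ stays as near to $A$ as we wish. In particular, given $\epsilon>0$, we may assume that $q\le\epsilon$ initially and that $4\delta\le\epsilon^2/(1+\epsilon)$ along the whole orbit. Then $q\le\epsilon$ along the whole orbit, by \eqref{eq:q}. So $\cA$ is stable, and hence it attracts every compact set.

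Since $\cA$ attracts every point, any fixed point of $f$ lies in $\cA$. There $f$ acts as $R$, which has no fixed point.
\end{proof}

\end{document}
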